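# Critical well-posedness of Maxwell–Dirac in dimensions $d\ge4$ with arbitrary mass and large electromagnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Maxwell–Dirac system in Coulomb gauge on $\mathbb R^{1+d}$, $d\ge4$, in the scale-critical Sobolev space. For every value of the mass we prove local well-posedness for data of any size. We prove global well-posedness and modified scattering when the electromagnetic data are arbitrary and the spinor is small in terms of their norm. Gavrus and Oh obtained the global statement for zero mass, with both components small. The proof is self-contained. It rests on an endpoint estimate for local $L^2$ norms of waves and on an exactly unitary renormalization.

## 1. Introduction

Let $\alpha^1,\dots,\alpha^d,\beta$ be hermitian matrices that anticommute pairwise and square to the identity, and put $\alpha^0=1$. In signature $(-,+,\dots,+)$, the Maxwell–Dirac system for a spinor $\psi$ of mass $m\in\mathbb R$ and a real 1-form $A_\mu$ with curvature $F_{\mu\nu}$ is
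$$\partial^\nu F_{\mu\nu}=-\langle\psi,\alpha_\mu\psi\rangle,\qquad i\alpha^\mu(\partial_\mu+iA_\mu)\psi=m\beta\psi.\tag{MD}$$
Write $A=(A_1,\dots,A_d)$, $D=-i\nabla$, $H_m=\alpha\cdot D+m\beta$ and $\Box=-\partial_t^2+\Delta$, and let $\mathcal P$ be the Leray projection. In the Coulomb gauge $\operatorname{div}A=0$ the system becomes
$$(i\partial_t-H_m)\psi=(A_0+\alpha\cdot A)\psi,\qquad \Box A=\mathcal P\langle\alpha\psi,\psi\rangle,\qquad A_0=(-\Delta)^{-1}|\psi|^2.\tag{MD-CG}$$

Set $\|f\|_{H^r_m}=\|(m^2-\Delta)^{r/2}f\|_{L^2}$ and $A[t]=(A,\partial_tA)(t)$. The critical data space is
$$\mathcal D=H^s_m\times\mathcal E,\qquad s=\tfrac{d-3}2,$$
where $\mathcal E$ consists of the real divergence-free pairs in $\dot H^{s+1/2}\times\dot H^{s-1/2}$. A *free field* is a solution of $\Box A=0$ with $A[0]\in\mathcal E$. We denote by $A^{free}$ the free field with the same data as $A$.

**Theorem 1.1.** *Let $d\ge4$, $m\in\mathbb R$ and $(\psi_0,A[0])\in\mathcal D$.*

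1. *There is an interval $I=[-T,T]$, $T>0$, on which (MD-CG) has a solution $(\psi,A[\cdot])\in C(I;\mathcal D)$ with these data. It is the only one with $\psi$ in the space $Y(I)$ of Section 3, and it solves (MD).*

2. *For every $E>0$ there is $\epsilon(E)>0$, independent of $m$, such that if*
$$\|A[0]\|_{\mathcal E}<E,\qquad\|\psi_0\|_{H^s_m}<\epsilon(E),$$
*then (1) holds with $I=\mathbb R$, and $\sup_t\|\psi(t)\|_{H^s_m}\lesssim_E\|\psi_0\|_{H^s_m}$.*

3. *In both cases, for each compact interval $I'\subset I$, the solution map is defined near the given data and is continuous into $C(I';\mathcal D)$. If all derivatives of the data lie in $\mathcal D$, the solution is smooth.*

4. *In case (2), for each sign there is a free field $A^{\pm\infty}$ with $\|(A-A^{\pm\infty})[t]\|_{\mathcal E}\to0$ as $t\to\pm\infty$. For either choice $B=A^{free}$ or $B=A^{\pm\infty}$, there is a solution of $(i\partial_t-H_m-\alpha\cdot B)\psi^{\pm\infty}=0$ with*
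$$\|(\psi-\psi^{\pm\infty})(t)\|_{H^s_m}\to0\qquad(t\to\pm\infty).$$
*If the dyadic pieces of the data satisfy $\sum_{\mu\le1}\|P_\mu A[0]\|_{\mathcal E}<\infty$, one may also take $B=0$.*

**Remark 1.2.** The main theorem of Gavrus and Oh [GO] is the case in which $m=0$ and $E$ is small. They left nonzero mass open. As in their work, uniqueness is conditional. We do not treat $d=3$, or the long-time behavior of large spinors.

### 1.1. Previous work

The critical theory began with the Maxwell–Klein–Gordon system (MKG). Small data without mass were treated by Rodnianski–Tao [RT] for $d\ge6$ and by Krieger–Sterbenz–Tataru [KST] for $d=4$. Gavrus [G] extended the small data theorem to massive MKG. For massless MKG in $d=4$, where the energy is coercive, large data were treated by Oh–Tataru [OT1, OT2, OT3] and Krieger–Lührmann [KL].

For (MD) with $d\ge4$, the only critical result we know of is [GO]. Lee [L] proved global existence and scattering for massive (MD) in $d=4$, in Lorenz gauge, for small data in weighted spaces of high regularity. In $d=3$, D'Ancona–Foschi–Selberg [DFS] proved almost critical local well-posedness, and Herr–Ifrim–Spitz [HIS] and Cho–Lee [CL] proved modified scattering for small localized data. A large Maxwell field coupled to a small matter field was studied for MKG in $d=3$, with weighted data, by Yang [Y] and Fang–Wang–Yang [FWY].

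### 1.2. Main ideas

From [KST, GO] we take the splitting of $A$ into a free field and a dyadically summable remainder, and the use of auxiliary $L^1L^\infty$-type norms. The bilinear null structure is that of [DFS, GO]. We regard the mass, in the classical way, as an extra component of the frequency. This makes every estimate uniform in $m$. Two further ingredients carry the proof.

*An endpoint estimate for local $L^2$ norms.* For a wave $u$ of frequency $\lambda$ we show
$$\sum_{R\ge1/\lambda}R^{-2}\int\sup_{q}\|u(t)\|_{L^2(q)}^2\,dt\lesssim\lambda\|u(0)\|_{L^2}^2,\tag{1.1}$$
where $R$ is dyadic and $q$ ranges over cubes of side $R$. For a single $R$, this is the improved Strichartz estimate of Klainerman–Tataru [KlT], in the physical space form of [KRT]. We sum in $R$ by an argument in the spirit of Keel–Tao [KeT].

This summability removes the logarithmic divergence in $d=4$ for which [KST, GO, G] use null frame spaces and the trilinear null structure of Machedon–Sterbenz [MS]. We need neither tool. A related device appears in [G], where Lorentz space Strichartz estimates remove logarithms at low frequencies and very small angles.

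*Unitary renormalization.* The low-high interaction with $A^{free}$ must be conjugated away, as in [RT, KST], and we use their angular cutoff. In place of a pseudodifferential parametrix we take an ordered product of exponentials of self-adjoint operators. This resembles the wave map gauges of Tao [T] and Sterbenz–Tataru [ST]. The product is unitary and its error is integrable in time in operator norm, so no smallness is required. The remaining terms are absorbed with a frequency gap and a subdivision of time, following [OT2].

## 2. Preliminaries

### 2.1. Notation and conventions

Constants never depend on $m$ or on time intervals. The numbers $\lambda,\mu,\nu,R$ lie in $2^{\mathbb Z}$, and $\theta\in\{1,\frac12,\frac14,\dots\}$. We write $L^pL^q=L^p_tL^q_x$. For operators, $\|\cdot\|$ is the norm on $L^2_x$ and $\|\cdot\|_{L^p}$ is its $L^p_t$ norm. We often use $s\ge\frac12$ and $\frac d2=s+\frac32$. Fix
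$$\delta=\tfrac1{8d+18},\qquad s'=s+\tfrac\delta4,\qquad\kappa=\tfrac1{1000d}.$$

To a spinor we attach the *lifted frequency* $\zeta=(\xi,m)$ and the generator $H=H_m$. To a potential we attach $\zeta=(\xi,0)$ and $H=|D|$. We put $\tilde f=e^{itH}f$ for functions and $\tilde C=e^{itH}Ce^{-itH}$ for operators.

For $n\in\mathbb S^d$ let $\Pi(n)=\frac12(1+(\alpha,\beta)\cdot n)$. The orthogonal projections $\Pi_\pm=\Pi(\pm\zeta/|\zeta|)$ satisfy $H_m=|\zeta|(\Pi_+-\Pi_-)$.

### 2.2. Frequency projections

Let $P_\lambda=\chi(|\zeta|/\lambda)$ be a smooth dyadic partition of unity with $\operatorname{supp}\chi\subset[\frac12,2]$, and write $f_\lambda=P_\lambda f$. We say that $f$ *has frequency* $\lambda$ if $\hat f$ is supported in $\lambda/8\le|\zeta|\le8\lambda$. Lifted frequencies add when a potential multiplies a spinor. Hence in any nonzero interaction the two largest of the three frequencies are comparable.

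Given $\theta$, let $\omega$ range over a maximal $\theta$-separated subset of $\mathbb S^{d-1}=\mathbb S^{d-1}\times\{0\}$. Let $\phi_\omega$ be a smooth partition of unity adapted to the caps $|n-\omega|\le2\theta$. It acts on potentials as the multiplier $\phi_\omega(\xi/|\xi|)$.

Fix a real even Schwartz function $k$ with $\hat k=1$ on $[-1,1]$ and $\operatorname{supp}\hat k\subset[-2,2]$. Put $k_\rho(t)=\rho k(\rho t)$ and $Q_{<\rho}f=e^{-itH}(k_\rho*\tilde f)$. We say that $f$ has *modulation at most* $\rho$ if the time spectrum of $\tilde f$ lies in $[-\rho,\rho]$. Define
$$Q^\nu_1=1,\qquad Q^\nu_\theta=Q_{<\nu\theta^2}\quad(\theta<1),\qquad\dot Q^\nu_\theta=Q^\nu_\theta-Q^\nu_{\theta/2}.$$
The time kernel of $\dot Q_\theta^\nu$ has mean zero. Its decaying primitive $\ell^\nu_\theta$ is real and satisfies
$$\dot Q^\nu_\theta f(t)=\int\ell^\nu_\theta(r)\,e^{-irH}\big[(\partial_t+iH)f\big](t-r)\,dr,\qquad|\ell^\nu_\theta(r)|\lesssim_n\langle\nu\theta^2r\rangle^{-n}.\tag{2.1}$$
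For $\theta<1$ the spectrum of $\ell_\theta^\nu$ lies in $|\tau|\le2\nu\theta^2$.

### 2.3. Local $L^2$ norms

Let $\|f\|_{p,R}$ be the $\ell^p_q$ norm of $\|f\|_{L^2(q)}$, where $q$ ranges over the dyadic cubes of side $R$. Write $\|f\|_{M_R}=\|f\|_{\infty,R}$. This norm increases with $R$, is at most $\|f\|_{L^2}$, and changes by a bounded factor under translation or doubling of $R$.

**Lemma 2.1.** *Suppose $\|\partial^\gamma c_\omega(\xi)\|_{\ell^2_\omega}\lesssim R^{|\gamma|}$ for $|\gamma|\le d+1$. Then for $1\le p\le\infty$,*
$$\big\|\,\|c_\omega(D)f\|_{\ell^2_\omega}\big\|_{p,R}\lesssim\|f\|_{p,R}.$$
*If each $c_\omega$ is supported in a set of measure at most $V$, then also*
$$\big\|\sup_\omega\|c_\omega(D)f\|_{L^\infty(q)}\big\|_{\ell^p_q}\lesssim V^{1/2}\|f\|_{p,R}.$$

*Proof.* Scale to $R=1$. If $f$ is supported in the unit cube, then $\|\hat f\|_{H^{d+1}}\lesssim\|f\|_{L^2}$. By Plancherel, $\langle x\rangle^{d+1}c_\omega(D)f$ has norm $\lesssim\|f\|_{L^2}$ in $L^2\ell^2_\omega$. By Cauchy–Schwarz in $\xi$, it has norm $\lesssim V^{1/2}\|f\|_{L^2}$ in $L^\infty$. Now translate and apply Young's inequality on $\mathbb Z^d$. ∎

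In particular $\|f\|_{L^\infty}\lesssim\lambda^{d/2}\|f\|_{M_{1/\lambda}}$ at frequency $\lambda$. If $f_1,f_2$ have frequencies $\lambda_1,\lambda_2$ and $\nu=\min(\lambda_0,\lambda_1,\lambda_2)$, then
$$\|P_{\lambda_0}(f_1f_2)\|_{L^2}\lesssim\nu^{d/2}\|f_1\|_{M_{1/\nu}}\|f_2\|_{L^2},\tag{2.2}$$
$$\|P_{\lambda_0}(f_1f_2)\|_{L^\infty}\lesssim\lambda_0^{d}\|f_1\|_{M_{1/\lambda_0}}\|f_2\|_{M_{1/\lambda_0}}.\tag{2.3}$$
For (2.2), dualize and put the factor of lowest frequency in $L^\infty$ on each cube. The bound (2.3) follows from the decay of the kernel of $P_{\lambda_0}$.

## 3. Function spaces

Spinors and forcing terms defined on an interval $I$ are extended by zero. Define
$$\|f\|_X=\|f\|_{L^\infty L^2}+\sup_{h>0}h^{-1/2}\|\tilde f(\cdot+h)-\tilde f\|_{L^2L^2}.$$
A *test function* is an element of $X$ with bounded time support. For $F\in L^1_{loc}L^2$, let $\|F\|_N$ be the supremum of $|\iint\langle F,v\rangle|$ over test functions with $\|v\|_X\le1$. Multiplication by $1_I$ is bounded on $X$, hence on $N$, and $\|F\|_N\le\|F\|_{L^1L^2}$.

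At frequency $\lambda$ put
$$\|f\|_{\mathcal M_\lambda}^2=\lambda^{-1}\sum_{R\ge1/\lambda}R^{-2}\|f\|^2_{L^2M_R},\qquad\|f\|_{S_\lambda}=\|f\|_X+\|f\|_{\mathcal M_\lambda}.$$
For spinors on $I$ put
$$\|u\|_{Y_\lambda}=\|u\|_{S_\lambda}+\lambda^{-d/2}\|(i\partial_t-H_m)u\|_{L^1(I;L^\infty)},$$
and define
$$\|\psi\|^2_{Y^r(I)}=\sum_\lambda\lambda^{2r}\|\psi_\lambda\|_{Y_\lambda}^2,\qquad\|F\|^2_{\mathcal N^r(I)}=\sum_\lambda\lambda^{2r}\big(\|F_\lambda\|_N+\lambda^{-d/2}\|F_\lambda\|_{L^1L^\infty}\big)^2.$$
Here $Y^r(I)$ is a Banach space of functions in $C(I;H^r_m)$. We omit $r$ when $r=s$.

For a potential of frequency $\mu$ put
$$\|a\|_{Z_\mu}=\sum_\theta\mu^{-1/2}(\mu\theta)^{s+2}\int\sup_\omega\|\phi_\omega\dot Q^\mu_\theta a(t)\|_{M_{1/(\mu\theta)}}\,dt.$$
For a scalar $A_0$ and a complex divergence-free vector field $a$, put
$$\|(A_0,a)\|_{\mathcal A}=\sum_\mu\Big(\mu^{s+1}\|P_\mu A_0\|_{L^2L^2}+\|P_\mu A_0\|_{L^1L^\infty}+\mu^{s+\frac12}\|a_\mu\|_{S_\mu}+\|a_\mu\|_{Z_\mu}\Big).$$

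**Lemma 3.1.** *If $f$ has frequency $\lambda$, then for all $\rho$ and $\theta$,*
$$\|(1-Q_{<\rho})f\|_{L^2L^2}\lesssim\rho^{-1/2}\|f\|_X,\qquad\|f\|_{L^2L^\infty}\lesssim\lambda^{s+1}\|f\|_{S_\lambda},\tag{3.1}$$
$$\sum_{\nu\le\lambda}(\nu\theta)^2\|Q^\nu_\theta f\|^2_{L^2M_{1/(\nu\theta)}}\lesssim\lambda\|f\|_{S_\lambda}^2.\tag{3.2}$$
*If $f$ is a spinor, then*
$$\|\dot Q^\lambda_\theta f\|_{L^1L^\infty}\lesssim\theta^{-2d-4}\lambda^{s+\frac12}\|f\|_{Y_\lambda}.\tag{3.3}$$
*Finally, if $\|F\|_N<\infty$, then $\|1_{[T,\infty)}F\|_N\to0$ as $T\to\infty$.*

*Proof.* The bounds (3.1) follow from Minkowski's inequality and Lemma 2.1. With $R=1/(\nu\theta)$, the first of them gives
$$\|Q^\nu_\theta f\|_{L^2M_R}\lesssim\|f\|_{L^2M_R}+\nu^{1/2}R\|f\|_X,$$
and (3.2) follows.

For (3.3), use (2.1) and the bound $\|e^{-irH}\|_{L^\infty\to L^\infty}\lesssim\langle\lambda r\rangle^{d+1}$ at frequency $\lambda$. Extension by zero adds at most two point masses to $(\partial_t+iH)f$. By Bernstein's inequality they have size $\lesssim\lambda^{d/2}\|f\|_X$ in $L^\infty$.

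If the last claim fails, there are test functions $v_1,v_2,\dots$, bounded in $X$, with disjoint time supports and $\iint\langle F,v_j\rangle\ge c>0$. Disjointness gives $\|v_1+\dots+v_n\|_X\lesssim\sqrt n$, which contradicts $\|F\|_N<\infty$. ∎

## 4. Decomposition of the nonlinearity

A real field is written $A=a+\bar a$ with $a=\frac12(A+i|D|^{-1}\partial_tA)$. Then $(i\partial_t-|D|)a=\frac12|D|^{-1}\Box A$. For a free field we always write
$$b_\mu=\mu^{s+\frac12}\|a_\mu(0)\|_{L^2},\qquad\text{so that}\quad\|b\|_{\ell^2}\simeq\|A[0]\|_{\mathcal E}.$$

Put $J(\psi,\varphi)=\langle\alpha\psi,\varphi\rangle$, and define $\mathbf A(\psi,\varphi)=(\mathbf A_0,\mathbf a)$ by
$$\mathbf A_0=(-\Delta)^{-1}\langle\psi,\varphi\rangle,\qquad(i\partial_t-|D|)\mathbf a=\tfrac12|D|^{-1}\mathcal PJ(\psi,\varphi),\qquad\mathbf a(0)=0.$$
Let $\mathcal V[A_0,a]=A_0+\alpha\cdot(a+\bar a)$. Then (MD-CG) is equivalent to
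$$(i\partial_t-H_m-\alpha\cdot A^{free})\psi=\mathcal F(\psi):=\mathcal V[\mathbf A(\psi,\psi)]\psi,\qquad A=A^{free}+2\operatorname{Re}\mathbf a(\psi,\psi).\tag{4.1}$$
The products make sense at each time, because $H^s_m\subset L^{2d/3}$, $\dot H^{s+1/2}\subset L^d$, and $(-\Delta)^{-1}$ maps $L^{d/3}$ to $L^d$.

## 5. Statement of the main estimates

**Lemma 5.1.** *For $f$ of frequency $\lambda$ on $I\ni t_0$, and either generator $H$,*
$$\|f\|_{S_\lambda}\lesssim\|f(t_0)\|_{L^2}+\|1_I(i\partial_t-H)f\|_N.$$

For a free field $\dot Q^\mu_\theta a=0$, so this lemma gives $\|(0,a)\|_{\mathcal A}\lesssim\|b\|_{\ell^1}$.

**Proposition 5.2.** *For $I\ni0$,*
$$\|\mathbf A(\psi,\varphi)\|_{\mathcal A}+\sum_\mu\mu^{s-\frac12}\|P_\mu\mathcal PJ(\psi,\varphi)\|_N\lesssim\|\psi\|_{Y(I)}\|\varphi\|_{Y(I)}.\tag{5.1}$$
*Moreover, for fixed $\varphi\in Y(I_0)$, the quantity*
$$\eta(I,\varphi)=\sup_{\|\psi\|_{Y(I)}\le1}\big(\|\mathbf A(1_I\varphi,\psi)\|_{\mathcal A}+\|\mathbf A(\psi,1_I\varphi)\|_{\mathcal A}\big)$$
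*tends to zero as $I\subset I_0$ shrinks to $\{0\}$.*

**Proposition 5.3.** *We have*
$$\|\mathcal V[A_0,a]\psi\|_{\mathcal N(I)}\lesssim\|(A_0,a)\|_{\mathcal A}\|\psi\|_{Y(I)}.\tag{5.2}$$
*For a free field $A$,*
$$\|(\alpha\cdot A)\psi\|_{\mathcal N(I)}\lesssim\Big(\|b\|_{\ell^\infty}+\sum_{\mu\le1}\min(1,\mu|I|)\,b_\mu\Big)\|\psi\|_{Y^s\cap Y^{s'}(I)}.\tag{5.3}$$

**Theorem 5.4.** *Let $A$ be a free field with $\|A[0]\|_{\mathcal E}\le E$. Let $t_0\in I$, $\psi_0\in H^s_m$ and $F\in\mathcal N(I)$. Then*
$$(i\partial_t-H_m-\alpha\cdot A)\psi=F,\qquad\psi(t_0)=\psi_0$$
*has a unique solution in $Y(I)$. For $r\in\{s,s'\}$ it satisfies*
$$\|\psi\|_{Y^r(I)}\lesssim_E\|\psi_0\|_{H^r_m}+\|F\|_{\mathcal N^r(I)}\tag{5.4}$$
*whenever the right side is finite.*

Lemma 5.1 is proved in Section 9.1, independently of Sections 6–8. The two propositions are proved in Section 8, and Theorem 5.4 in Section 9.3.

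## 6. Proof of the main theorem

Fix $E>\|A[0]\|_{\mathcal E}$. Let $\mathcal L(\psi_0,F)$ be the solution operator of Theorem 5.4 for $A^{free}$ and $t_0=0$.

**Step 1: Existence.** Let $\varphi=\mathcal L(\psi_0,0)$, and take $\Theta>0$ with $\Theta\ge\|\varphi\|_{Y(\mathbb R)}$. Consider $\Phi(\psi)=\mathcal L(\psi_0,\mathcal F(\psi))$ on the ball in $Y(I)$ with center $\varphi$ and radius $\varrho\le\Theta$. By (5.2),
$$\|\mathcal F(\psi)-\mathcal F(\psi')\|_{\mathcal N}\lesssim\big(\eta(I,\psi)+\eta(I,\psi')\big)\big(\|\psi\|_Y+\|\psi'\|_Y\big)\|\psi-\psi'\|_Y.\tag{6.1}$$
Write $\eta=\eta(I,\varphi)$. On the ball, (5.1) gives $\eta(I,\psi)\lesssim\eta+\varrho$ and $\|\mathbf A(\psi,\psi)\|_{\mathcal A}\lesssim\eta\Theta+\varrho^2$. Hence
$$\|\Phi(\psi)-\varphi\|_Y\le C_E(\eta\Theta+\varrho^2)\Theta,\qquad\operatorname{Lip}\Phi\le C_E(\eta+\varrho)\Theta.$$

We arrange that these bounds are at most $\varrho/2$ and $1/2$. For (1), choose first $\varrho$ and then $I$ small. For (2), take $\varrho=\Theta\simeq_E\epsilon(E)$ small. Since $\eta\lesssim\Theta$, this choice works on every interval. The fixed point solves (4.1). In case (2), the estimate $\|\psi\|_Y\lesssim_E\|\psi_0\|_{H^s_m}+\|\psi\|_Y^3$ gives the stated bound.

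**Step 2: Uniqueness.** Suppose that two solutions agree at some time, which we translate to $0$. By (5.4), (6.1) and the last part of Proposition 5.2, they agree on a neighborhood of $0$. The set of times at which they agree is therefore open and closed.

**Step 3: Continuous dependence.** Let $I$ be bounded and let $(\psi^n_0,A^n[0])\to(\psi_0,A[0])$. Denote the corresponding operators by $\mathcal L_n$ and $\Phi_n$. We claim that $\mathcal L_n(f,F)\to\mathcal L(f,F)$ in $Y(I)$ for all $(f,F)\in H^s_m\times\mathcal N(I)$.

By the uniform bound (5.4), we may assume that $f$ and $F$ have finitely many dyadic pieces. Then $u=\mathcal L(f,F)\in Y^s\cap Y^{s'}$, and by (5.3),
$$\mathcal L_n(f,F)-u=\mathcal L_n\big(0,\alpha\cdot(A^{n,free}-A^{free})u\big)\to0.$$
So for large $n$, $\Phi_n$ is a contraction of the ball in Step 1. Its fixed point satisfies $\|\psi^n-\psi\|_Y\le2\|\Phi_n(\psi)-\Phi(\psi)\|_Y\to0$. Convergence of $A^n$ follows from (5.1).

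**Step 4: Smoothness.** Suppose that all derivatives of the data lie in $\mathcal D$. A superscript $y$ denotes translation by $y\in\mathbb R^d$. Since $\sum_\mu\mu^nb_\mu<\infty$ for every $n\ge1$, the map $y\mapsto(0,a^{free,y}-a^{free})$ is smooth into $\mathcal A$. By the implicit function theorem, the equation
$$u=\mathcal L\big(\psi_0^y,\ \alpha\cdot(A^{free,y}-A^{free})u+\mathcal F(u)\big)$$
has a solution in $Y(I)$ depending smoothly on small $y$. By Step 2 this solution is $\psi^y$. Thus all spatial derivatives of $\psi$ lie in $Y(I)$. The bound (5.1) controls the spatial derivatives of $A$, and the equations give the time derivatives.

Smooth solutions satisfy $\partial_t|\psi|^2+\operatorname{div}J(\psi,\psi)=0$, and therefore solve (MD). By Step 3 and density, so do all the solutions constructed above.

**Step 5: Scattering.** We treat $t\to+\infty$. By (5.1) and the last part of Lemma 3.1, $e^{it|D|}\mathbf a(t)$ converges in the norm $\sum_\mu\mu^{s+1/2}\|P_\mu\cdot\|_{L^2}$. This gives $A^{+\infty}$, and the dyadic norms of $A^{+\infty}-A^{free}$ are summable.

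Hence for either choice of $B$, (5.2) shows that $F=(i\partial_t-H_m-\alpha\cdot B)\psi\in\mathcal N(\mathbb R)$. Let $\psi^T$ solve the homogeneous equation with $\psi^T(T)=\psi(T)$. By Theorem 5.4 and Lemma 3.1,
$$\sup_{t\ge T}\|(\psi-\psi^T)(t)\|_{H^s_m}\lesssim_E\|1_{[T,\infty)}F\|_{\mathcal N}\to0.$$
By Theorem 5.4 again, $\psi^T$ is Cauchy in $L^\infty H^s_m$. Its limit is $\psi^{+\infty}$.

Finally, suppose $\sum_{\mu\le1}b_\mu<\infty$. If $u\in Y^s\cap Y^{s'}$ solves the homogeneous equation with $B=A^{free}$, then $(i\partial_t-H_m)u\in\mathcal N(\mathbb R)$ by (5.3). The preceding argument shows that $u$ scatters with $B=0$. By (5.4), such solutions approximate $\psi^{+\infty}$ in $L^\infty H^s_m$, so $\psi$ scatters with $B=0$ too. ∎

## 7. Interlude: null form estimates

Let $f_0$ be a divergence-free potential and let $f_1,f_2$ be spinors, with frequencies $\lambda_0,\lambda_1,\lambda_2$. Whenever three frequencies interact, **$\nu$ denotes the smallest and $\lambda$ the largest**, and $Q_\theta=Q_\theta^\nu$. Put
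$$\Gamma(f_0,f_1,f_2)=\int\langle(\alpha\cdot f_0)f_1,f_2\rangle\,dx,\qquad\Lambda=\int\Gamma\,dt.$$

### 7.1. Geometry and a fixed-time estimate

For lifted frequencies with $\zeta_2=\zeta_0+\zeta_1$ and signs $\sigma_0=+$, $\sigma_1$, $\sigma_2$, put
$$n_i=\sigma_i\zeta_i/|\zeta_i|,\qquad\Omega=|\zeta_0|+\sigma_1|\zeta_1|-\sigma_2|\zeta_2|.$$

**Lemma 7.1.** *If $|\Omega|\le6\nu\theta^2$, then $|n_i-n_j|\le20\theta$ for all $i,j$.*

*Proof.* Let $e_0,e_1,e_2$ be the three signed terms of $\Omega$. Then $\sum e_in_i=0$. Taking the scalar product with $n_j$ gives
$$\Omega=\tfrac12\sum_{i\ne j}e_i|n_i-n_j|^2.$$
Choose $j$ so that the other two $e_i$ have the same sign, and use $|e_i|\ge\nu/8$. ∎

**Lemma 7.2.** *There are translation-invariant forms $\Gamma_\theta$, with $\Gamma_1=\Gamma$, whose symbols on each component $(\Pi_{\sigma_1}f_1,\Pi_{\sigma_2}f_2)$ agree with that of $\Gamma$ where $|\Omega|\le6\nu\theta^2$. With $R=1/(\nu\theta)$ and $\sum1/p_i=1$, they satisfy*
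$$|\Gamma_\theta(f_0,f_1,f_2)|\lesssim\nu^{-1/2}R^{-s-2}\prod_{i=0}^2\|f_i\|_{p_i,R}.\tag{7.1}$$
*If $\lambda_0=\nu$ and $p_0=\infty$, one may replace $\|f_0\|_{M_R}$ by $\sup_\omega\|\phi_\omega f_0\|_{M_R}$.*

*Proof.* Let $\phi'_\omega$ be a bump function on $\mathbb S^d$ at scale $\theta$, equal to $1$ where $|n-\omega|\le22\theta$. Define
$$\Gamma_\theta=\sum_{\omega,\sigma_1,\sigma_2}\Gamma\big(\phi_\omega\mathcal Pf_0,\ \phi_\omega'(n_1)\Pi(n_1)f_1,\ \phi_\omega'(n_2)\Pi(n_2)f_2\big).$$
Lemma 7.1 gives the statement about symbols.

If $e\cdot\omega=0$, then $\Pi(\omega)(\alpha\cdot e)\Pi(\omega)=\Pi(\omega)\Pi(-\omega)(\alpha\cdot e)=0$. So each summand vanishes when the symbols of $\mathcal P$, $\Pi(n_1)$ and $\Pi(n_2)$ are all frozen at $\omega$. Freezing them one at a time writes $\Gamma_\theta$ as a sum of $O(1)$ terms
$$\theta\sum_\omega\Gamma\big(c^0_\omega(D)f_0,\ c^1_\omega(D)f_1,\ c^2_\omega(D)f_2\big).$$
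After inserting radial cutoffs, we have $|\partial^\gamma c^i_\omega|\lesssim(\lambda_i\theta)^{-|\gamma|}\le R^{|\gamma|}$. The supports have bounded overlap in $\omega$ and measure $\lesssim\lambda_i^d\theta^{d-1}$.

On each cube of side $R$, put a factor of frequency $\nu$ in $\ell^\infty_\omega L^\infty$ and the other two in $\ell^2_\omega L^2$. Lemma 2.1 gives (7.1), because $\theta(\nu^d\theta^{d-1})^{1/2}=\nu^{-1/2}R^{-s-2}$. For the last claim, note that $c^0_\omega$ contains the factor $\phi_\omega$, and apply Lemma 2.1 to each $\phi_\omega f_0$ separately. ∎

### 7.2. Space-time estimates

Assume that all $f_i\in L^\infty L^2$ and that one of them lies in $L^1L^2$. If all three have modulation at most $2\nu\theta^2$, only $|\Omega|\le6\nu\theta^2$ contributes to $\Lambda$. In that case $\Lambda=\int\Gamma_\theta\,dt$.

For general $f_i$, it follows from (7.1) that $\Lambda(Q_\theta f_0,Q_\theta f_1,Q_\theta f_2)\to0$ as $\theta\to0$. Telescoping gives
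$$\Lambda(f_0,f_1,f_2)=\sum_\theta\sum_{i=0}^2\Lambda_{i,\theta}.\tag{7.2}$$
In $\Lambda_{i,\theta}$, the operator $\dot Q_\theta$ acts on $f_i$, $Q_{\theta/2}$ acts on the earlier arguments, and $Q_\theta$ on the later ones. Each term can be computed with either $\Gamma$ or $\Gamma_\theta$.

**Proposition 7.3.**

1. *If two of the $f_i$ have $S_{\lambda_i}$ norm at most $1$ and the third has $X$ norm at most $1$, then $|\Lambda_{i,\theta}|\lesssim(\nu\theta)^s\lambda^{1/2}$ and $|\Lambda|\lesssim\nu^s\lambda^{1/2}$.*
2. *If in addition one of those two is a spinor of frequency $\nu$ with $Y_\nu$ norm at most $1$, then $|\Lambda|\lesssim\nu^s\lambda^{1/2}(\nu/\lambda)^\delta$.*
3. *If $\lambda_0=\nu$, then $|\Lambda|\lesssim(\nu^{s+1/2}\|f_0\|_{S_\nu}+\|f_0\|_{Z_\nu})\|f_1\|_X\|f_2\|_X$.*

*Proof.* Let $\{i,j,l\}=\{0,1,2\}$. In (7.1), place argument $i$ in $L^2L^2$, argument $j$ in $L^2M_R$ and argument $l$ in $L^\infty L^2$. By (3.1) and (3.2), the first two cost $\nu^{1/2}R$ and $\lambda_j^{1/2}R$. Hence
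$$|\Lambda_{i,\theta}|\lesssim(\nu\theta)^s\lambda_j^{1/2}\|f_i\|_X\|f_j\|_{S_{\lambda_j}}\|f_l\|_X.\tag{7.3}$$
This proves (1).

For (2), if $f_i$ is not the distinguished spinor, choose that spinor as $f_j$ and gain $(\nu/\lambda)^{1/2}$. If it is, Hölder's inequality and (3.3) also give $|\Lambda_{i,\theta}|\lesssim\theta^{-2d-4}\nu^{s+1/2}$. We conclude with
$$\sum_\theta\min\big(\theta^{1/2},\ \theta^{-2d-4}(\nu/\lambda)^{1/2}\big)\lesssim(\nu/\lambda)^\delta.$$

For (3), take $j=0$ when $i\ne0$. The terms with $i=0$ are bounded by the last statement of Lemma 7.2 and the definition of $Z_\nu$. ∎

## 8. Proof of the bilinear estimates

Here the three frequencies are $\mu$ for the potential and $\lambda_1,\lambda_2$ for the spinors.

### 8.1. Proof of Proposition 5.2

Let $u_1,u_2$ have frequencies $\lambda_1,\lambda_2$ and $\|u_i\|_{Y_{\lambda_i}}\le1$. The two inputs are treated alike, so assume $\lambda_2\le\lambda_1$. We will bound the left side of (5.1) for this pair by
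$$C(\lambda_1\lambda_2)^s(\lambda_2/\lambda_1)^\delta.\tag{8.1}$$
Schur's test then gives (5.1). There are two regimes: either $\mu\le\lambda_2\simeq\lambda_1$, or $\lambda_2<\mu\simeq\lambda_1$. The second contains $O(1)$ values of $\mu$. Write $j_\mu=P_\mu\mathcal PJ(u_1,u_2)$.

**Step 1: The elliptic part.** By (2.2),
$$\mu^{s+1}\|P_\mu\mathbf A_0\|_{L^2L^2}+\mu^{s-1}\|j_\mu\|_{L^2L^2}\lesssim\mu^{s-1}\nu^{s+\frac12}\lambda_2^{1/2}\lesssim(\lambda_1\lambda_2)^s(\nu/\lambda)^{1/2}.$$
In particular, the dyadic expansion of $P_\mu\mathcal PJ(\psi,\varphi)$ converges absolutely in $L^2L^2$.

In the first regime, (2.3) and Cauchy–Schwarz in $\mu$ give
$$\sum_\mu\|P_\mu\mathbf A_0\|_{L^1L^\infty}\lesssim\sum_\mu\mu^{d-4}\prod_{i=1,2}\mu\|u_i\|_{L^2M_{1/\mu}}\lesssim\lambda_1^{2s}.$$
When $d=4$ this uses the sum over scales in $\mathcal M_\lambda$. In the second regime, (3.1) gives the bound $\mu^{-2}(\lambda_1\lambda_2)^{s+1}$, which is also acceptable.

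**Step 2: The $N$ and $S$ norms.** We have $\int g\cdot\overline{j_\mu}\,dx=\Gamma(P_\mu\mathcal Pg,u_2,u_1)$. Use Proposition 7.3(1) in the first regime and 7.3(2) in the second. With Lemma 5.1 this gives
$$\mu^{s+\frac12}\|\mathbf a_\mu\|_{S_\mu}\lesssim\mu^{s-\frac12}\|j_\mu\|_N\lesssim(\lambda_1\lambda_2)^s(\nu/\lambda)^\delta,$$
which sums to (8.1).

**Step 3: Reduction of the $Z$ norm.** Let $z_{\mu,\theta}$ be the $\theta$-summand of $\|\mathbf a_\mu\|_{Z_\mu}$, and put $R=1/(\mu\theta)$. On a fixed enlargement of the sector of $\phi_\omega$ at frequency $\mu$,
$$|\partial_\xi^\gamma(|\xi|-\omega\cdot\xi)|\lesssim\mu\theta^2R^{|\gamma|}.$$
Since $e^{-ir\omega\cdot D}$ is a translation, Lemma 2.1 gives, for $G$ of frequency $\mu$,
$$\sup_\omega\|\phi_\omega e^{-ir|D|}|D|^{-1}G\|_{M_R}\lesssim\mu^{-1}\langle\mu\theta^2r\rangle^{d+1}\|G\|_{M_R}.$$
Therefore (2.1) yields
$$z_{\mu,\theta}\lesssim\theta^s\mu^{s-\frac12}\|G\|_{L^1M_R}\tag{8.2}$$
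with $G=j_\mu$. For $\theta<1$, the spectrum of $\ell^\mu_\theta$ allows more freedom. We may take any $G$ of frequency $\mu$ such that $j_\mu-G$ annihilates every $g\in L^1L^2$ of modulation at most $2\mu\theta^2$.

For dyadic $\vartheta\le1$, define $G_\vartheta$ at each time by
$$\begin{aligned}\int g\cdot\overline{G_\vartheta}\,dx={}&\Gamma_\vartheta(g',Q_\vartheta u_2,Q_\vartheta u_1)\\&+\sum_{\theta'>\vartheta}\Big[\Gamma_{\theta'}(g',\dot Q_{\theta'}u_2,Q_{\theta'}u_1)+\Gamma_{\theta'}(g',Q_{\theta'/2}u_2,\dot Q_{\theta'}u_1)\Big],\end{aligned}$$
where $g'=P_\mu\mathcal Pg$. If every form is replaced by $\Gamma$, the right side telescopes to $\int g\cdot\overline{j_\mu}$. So $G_1=j_\mu$, and by Section 7.2, $G_\vartheta$ may be used in (8.2) whenever $\nu\vartheta^2\ge\mu\theta^2$.

Put $e_i(\nu,\vartheta)=\lambda_i^{-1/2}\nu\vartheta\|Q_\vartheta u_i\|_{L^2M_{1/(\nu\vartheta)}}$. By (3.2), $\sum_{\nu\le\lambda_i}e_i(\nu,\vartheta)^2\lesssim1$. Apply (7.1) with exponents $(1,\infty,\infty)$ to the first term of $G_\vartheta$. The other terms have $L^1L^2$ norm $\lesssim(\nu\theta')^s\lambda^{1/2}$, by the computation giving (7.3). Hence
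$$\|G_\vartheta\|_{L^1M_{1/(\nu\vartheta)}}\lesssim\nu^{s-\frac12}(\lambda_1\lambda_2)^{1/2}e_1e_2+\nu^s\lambda^{1/2}.\tag{8.3}$$

**Step 4: Summation of the $Z$ norm.** In the first regime $\nu=\mu$, and we take $\vartheta=\theta$. Then
$$z_{\mu,\theta}\lesssim\theta^s\Big(\mu^{2s-1}\lambda_1\,e_1(\mu,\theta)e_2(\mu,\theta)+\mu^{2s-\frac12}\lambda_1^{1/2}\Big).$$
Since $2s\ge1$, summing first in $\mu$ and then in $\theta$ gives $O(\lambda_1^{2s})$.

In the second regime $\nu=\lambda_2$. If $\mu\theta^2\le\nu$, take the smallest $\vartheta$ with $\nu\vartheta^2\ge\mu\theta^2$. Then $R\lesssim1/(\nu\vartheta)$, so (8.2) and (8.3) give $z_{\mu,\theta}\lesssim\theta^s(\lambda\nu)^s$.

If instead $\mu\theta^2>\nu$, take $G=j_\mu$ and use
$$\|j_\mu\|_{L^1M_R}\lesssim\|u_1\|_{L^2M_R}\|u_2\|_{L^2L^\infty}\lesssim\lambda^{1/2}R\,\nu^{s+1}.$$
This gives $z_{\mu,\theta}\lesssim\theta^{s-1}(\nu/\lambda)(\lambda\nu)^s\lesssim\theta^s(\nu/\lambda)^{1/2}(\lambda\nu)^s$. Altogether $\sum_\theta z_{\mu,\theta}\lesssim(\nu/\lambda)^{1/4}(\lambda\nu)^s$, and (8.1) follows.

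**Step 5: Short intervals.** By (8.1), the pairs $(\lambda_1,\lambda_2)$ outside a large finite set contribute arbitrarily little to $\eta(I,\varphi)$, uniformly in $I$. For a fixed pair, Bernstein's inequality bounds $j_\mu$ and $P_\mu\langle u_1,u_2\rangle$ by $C\mu^{d/2}$ in $L^\infty L^2$. By Lemma 5.1 and (8.2) with $G=j_\mu$, the $\mu$-summand of the $\mathcal A$ norm is
$$\lesssim|I|\mu^{d-2}+|I|^{1/2}\mu^{d-5/2}.$$
The sum over $\mu\lesssim\lambda_1$ tends to zero with $|I|$. ∎

### 8.2. Proof of Proposition 5.3

Let the input $u$ have frequency $\lambda_1$, and let $\lambda_2$ be the output frequency.

**Step 1: Bounds without null structure.** Suppose $B$ has frequency $\mu$ and $\|B\|_{L^2M_R}\le\mu^{-s}R$ for $R\ge1/\mu$. This holds for $P_\mu A_0$, $a_\mu$ and $\bar a_\mu$ after dividing by $\mu^{s+1}\|P_\mu A_0\|_{L^2L^2}$ or $\mu^{s+1/2}\|a_\mu\|_{S_\mu}$. We claim that
$$\lambda_2^{s-\frac12}\|P_{\lambda_2}(Bu)\|_{L^2L^2}+\lambda_2^{s-\frac d2}\|P_{\lambda_2}(Bu)\|_{L^1L^\infty}\lesssim(\nu/\lambda)^{1/2}\lambda_1^s\|u\|_{S_{\lambda_1}}.\tag{8.4}$$

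Normalize $\lambda_1^s\|u\|_{S_{\lambda_1}}=1$. By (2.2), the first term is $\lesssim\lambda_2^{s-1/2}\nu^{s+1/2}(\mu\lambda_1)^{-s}$. If $\lambda_2\simeq\lambda$, two $L^2L^\infty$ bounds control the second term by $\lambda_2^{-3/2}\mu^{1/2}\lambda_1$. If $\lambda_2=\nu$, (2.3) controls it by $(\nu/\lambda)^{2s-1/2}$. Each of these is $\lesssim(\nu/\lambda)^{1/2}$.

The estimate (8.4) handles the $L^1L^\infty$ part of the $\mathcal N$ norms. It also shows that our dyadic expansions converge absolutely in $L^2L^2$.

**Step 2: The scalar potential.** If $\mu=\nu$, use $L^1L^\infty\cdot L^\infty L^2\subset L^1L^2$. Otherwise $\mu\simeq\lambda$, and (2.2) gives
$$\lambda_2^s\|P_{\lambda_2}(P_\mu A_0\,u)\|_{L^1L^2}\lesssim\lambda_2^s\nu^{s+\frac12}\lambda_1^{1/2}\|P_\mu A_0\|_{L^2L^2}\|u\|_{S_{\lambda_1}}.$$
The coefficient is $\lesssim(\nu/\lambda)\mu^{s+1}\lambda_1^s$.

**Step 3: The vector potential.** The form containing $\bar a$ is the complex conjugate of $\Lambda$ with the spinors interchanged, so Proposition 7.3 covers both $a$ and $\bar a$. Use part (1) if $\nu=\lambda_2$ and part (2) if $\nu=\lambda_1$. In these two cases
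$$\lambda_2^s\|P_{\lambda_2}(\alpha\cdot(a_\mu+\bar a_\mu)u)\|_N\lesssim(\nu/\lambda)^\delta\,\mu^{s+\frac12}\|a_\mu\|_{S_\mu}\,\lambda_1^s\|u\|_{Y_{\lambda_1}}.\tag{8.5}$$
If $\nu=\mu$, then $\lambda_1\simeq\lambda_2$ and part (3) applies. Apply Schur's test in $(\lambda_1,\lambda_2)$ for each $\mu$, and then sum in $\mu$. This proves (5.2).

For (5.3), the terms covered by (8.4) and (8.5) sum with only $\|b\|_{\ell^\infty}$. When $\nu=\mu$, part (3) and the bound $\|a_\mu\|_{L^\infty L^\infty}\lesssim\mu b_\mu$ give the factor $\min(1,\mu|I|)b_\mu$. The number of dyadic $\mu\in(1,\lambda_1]$ is $O(\lambda_1^{s'-s})$, so (5.3) follows. ∎

## 9. Solvability of the covariant Dirac equation

In Sections 9.1 and 9.2 we scale the frequency to $1$. This changes $m$, and we may assume $|m|\le8$. Let $P'$ and $P''$ be smooth real cutoffs in $|\zeta|$. The first equals $1$ on $[\frac14,4]$ and is supported in $[\frac18,8]$. The second equals $1$ on $[\frac18,8]$ and is supported in $[\frac1{16},16]$. Let $\mathcal H$ be the space of $L^2$ functions of frequency $1$.

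### 9.1. The endpoint estimate and Duhamel's formula

**Lemma 9.1.** *Let $\mathcal U(t)$ be a bounded, strongly continuous family of operators on $L^2$. Suppose that for cubes $q,q'$ of sides $R,R'\ge1$ and $T=|t-t'|\ge1$,*
$$\|1_q\,\mathcal U(t)\mathcal U(t')^*1_{q'}\|\lesssim\Big(\frac{(R+T^{1/36})(R'+T^{1/36})}T\Big)^{3/2}.\tag{9.1}$$
*Then $\|\mathcal U(t)f\|_{\mathcal M_1}\lesssim\|f\|_{L^2}$.*

*Proof.* For arbitrary measurable choices of cubes $q_R(t)$, put $\mathcal T_Rf=R^{-1}1_{q_R(t)}\mathcal U(t)f\in L^2L^2$. By Schur's test it suffices to prove
$$\|\mathcal T_R\mathcal T_{R'}^*\|\lesssim(R/R')^{1/8}\qquad(1\le R\le R').$$
Divide time into intervals of length $T_0=R^{1/2}R'^{3/2}$. The numerator in (9.1) is at most $RR'+3R'T^{1/18}$. By Young's inequality, pairs of intervals that are neither equal nor adjacent contribute at most a constant times
$$\frac1{RR'}\int_{T_0}^\infty\frac{(RR')^{3/2}+R'^{3/2}T^{1/12}}{T^{3/2}}\,dT\lesssim(R/R')^{1/4}+R^{-1}R'^{-1/8}.$$
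On each interval $I_0$ we have $\|1_{I_0}\mathcal T_{R'}\|\lesssim T_0^{1/2}/R'=(R/R')^{1/4}$. For $R=R'$ these two bounds give $\|\mathcal T_R\|\lesssim1$. In general, the equal and adjacent pairs then contribute $\lesssim\|\mathcal T_R\|(R/R')^{1/4}$. ∎

We next record a weighted bound for the free flow. Let $w=(1+|x-x_0|/L)^d$ and $w'=(1+|x-x_0'|/L')^d$. Then
$$\|w^{-1}e^{\pm iTH}P''^2\,w'^{-1}\|\lesssim(LL'/T)^{3/2}.\tag{9.2}$$

To prove this, split the symbol smoothly into $O(1)$ pieces. On each piece, after relabeling coordinates, $\xi_1^2+m^2\simeq1$, with $m=0$ for potentials. The Hessian of $|\zeta|$ in $\xi'=(\xi_2,\dots,\xi_d)$ is then uniformly positive definite. Stationary phase in $\xi'$ and Plancherel in $x_1$ give the bound $T^{-(d-1)/2}$ from $L^1_{x'}L^2_{x_1}$ to $L^\infty_{x'}L^2_{x_1}$. By Hölder's inequality and unitarity, the left side of (9.2) is $\lesssim\min(1,(LL'/T)^{(d-1)/2})$. This suffices because $d\ge4$.

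**Lemma 9.2.** *Let $B(t)$ be self-adjoint on $\mathcal H$ and locally integrable in operator norm. Let $i\Sigma'=\tilde B\Sigma$ with $\Sigma(0)=1$. Suppose that for $f\in\mathcal H$ and $h>0$,*
$$\|e^{-itH}\Sigma(t)f\|_{\mathcal M_1}\le C_0\|f\|_{L^2},\qquad\|\Sigma(\cdot+h)-\Sigma\|_{L^2}\le C_0h^{1/2}.\tag{9.3}$$
*Then every $\mathcal H$-valued solution of $(i\partial_t-H-B)u=F\in L^1_{loc}\mathcal H$ on $I\ni t_0$ satisfies*
$$\|u\|_{S_1}\lesssim_{C_0}\|u(t_0)\|_{L^2}+\|F\|_N.$$

*Proof.* The argument is a direct form of the $U^2$–$V^2$ duality of [HHK]. By Fatou's lemma we may take $I$ bounded. Let $X_0$ be the space $X$ defined with $H=0$. Multiplication by the unitary family $\Sigma$ is bounded on $X_0$.

On $I$ write $u=e^{-itH}\Sigma z$, and extend $z$ by constants. Then $iz'=\Sigma^*\tilde F$, so
$$\Big|\int\langle z',v\rangle\,dt\Big|\lesssim\|F\|_N\|v\|_{X_0}.$$
We make three choices of $v$.

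First, a fixed vector times the indicator of an interval bounds $\|z-z(t_0)\|_{L^\infty L^2}$.

Second, let $v(t)=\int_{t-h}^tG$ with $\|G\|_{L^2L^2}\le1$. Then $\|v\|_{L^\infty L^2}\le h^{1/2}$ and $\|v(\cdot+h')-v\|_{L^2L^2}\le2\min(h,h')$. So $\|v\|_{X_0}\lesssim h^{1/2}$, which bounds $z(\cdot+h)-z$ in $L^2L^2$. This controls $z$ in $X_0$, and hence $u$ in $X$.

Third, let $\mathcal T(t)f=(R^{-1}1_{q_R(t)}e^{-itH}\Sigma(t)f)_{R\ge1}$. Let $G$ have unit norm in $L^2_t\ell^2_RL^2_x$, and put $v(t)=\int_t^\infty\mathcal T^*G$. The dual of the first bound in (9.3) gives
$$\|v(t+h)-v(t)\|_{L^2}^2\lesssim\int_t^{t+h}\|G\|^2,\qquad\|v\|_{L^\infty L^2}\lesssim1.$$
Thus $\|v\|_{X_0}\lesssim1$. Since $\int\langle\mathcal T(z-z(-\infty)),G\rangle=\int\langle z',v\rangle$, this bounds $u$ in $\mathcal M_1$. ∎

By (9.2), Lemma 9.1 applies to $\mathcal U=e^{-itH}P''$, which proves (1.1). Lemma 9.2 with $B=0$ then proves Lemma 5.1.

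### 9.2. Renormalization

Let $A$ be a free field with $\|A[0]\|_{\mathcal E}\le E$, and let $K\ge2^{10}$. For $\mu\le1/K$ define the self-adjoint operators
$$B_\mu=\sum_\sigma P'\Pi_\sigma(\alpha\cdot A_\mu)\Pi_\sigma P',\qquad\tilde\Psi_{\mu,\theta}=\ell^\mu_\theta*\tilde B_\mu,\qquad\tilde B_{\mu,\theta}=\partial_t\tilde\Psi_{\mu,\theta}.$$
They preserve $\mathcal H$ and commute with $P''$. With $\rho=\mu\theta^2$, the time spectrum of $\tilde B_{\mu,\theta}$ lies in $|\tau|\ge\rho/4$.

**Lemma 9.3.** *We have $B_\mu=\sum_\theta B_{\mu,\theta}$ and*
$$\rho^{-1/2}\|B_{\mu,\theta}\|_{L^2}+\rho^{1/2}\|\Psi_{\mu,\theta}\|_{L^2}\lesssim\theta^sb_\mu.\tag{9.4}$$
*The integral kernel of $\Psi_{\mu,\theta}(t)$ satisfies*
$$|\Psi_{\mu,\theta}(t;x,y)|\lesssim E\,\theta^{-4d-4}\langle x-y\rangle^{-2d-1}.\tag{9.5}$$

*Proof.* It suffices to treat the part containing $a_\mu$, since the other part is its adjoint. After conjugation by $e^{itH}$, its Fourier kernel depends on time through the factor $e^{-it\Omega}$. For $\theta<1$, the convolutions therefore retain only $|\Omega|\le2\rho$. So for every $\theta$ we may replace the form $\Gamma(a_\mu,\cdot,\cdot)$ by $\Gamma_\theta(a_\mu,\cdot,\cdot)$ before convolving. By (7.1) and Lemma 5.1, the resulting operator has $L^2_t$ norm
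$$\lesssim\mu^{-1/2}(\mu\theta)^{s+2}\|a_\mu\|_{L^2M_{1/(\mu\theta)}}\lesssim\rho^{1/2}\theta^sb_\mu.$$
Young's inequality gives (9.4). The same bound holds for $k_\rho*\tilde B_\mu$, which proves convergence of the telescoping sum.

For (9.5), write
$$\Psi_{\mu,\theta}(t)=\int\ell^\mu_\theta(r)\,e^{-irH}B_\mu(t-r)e^{irH}\,dr.$$
Let $\xi$ be the input frequency and $\xi_0$ the frequency of $A_\mu$. Since $B_\mu$ is diagonal in $\sigma$, the conjugation multiplies its symbol by
$$\exp\big(-ir\sigma(|(\xi+\xi_0,m)|-|(\xi,m)|)\big).$$
Each $\xi$-derivative of this factor costs $O(\langle\mu r\rangle)$. Also $\|\hat A_\mu(t)\|_{L^1}\lesssim\mu E$. Integrating by parts $2d+1$ times in $\xi$ bounds the kernel of the conjugated operator by
$$C\mu E\langle\mu r\rangle^{2d+1}\langle x-y\rangle^{-2d-1}.$$
Integration against $\ell^\mu_\theta$ gives (9.5). ∎

**Proposition 9.4.** *The operator*
$$B=\sum_{\mu\le1/K}\ \sum_{\theta\ge\mu^\kappa}B_{\mu,\theta}$$
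*satisfies (9.3), with a constant that depends on $E$ but not on $K$.*

*Proof.* By (9.4) the sum converges absolutely in $L^2_t$. The propagators of its finite subsums therefore converge in norm, locally uniformly in time. By Fatou's lemma it suffices to treat finite subsums with uniform constants.

Label the pairs $(\mu,\theta)$ by $j=1,\dots,n$ so that $\rho_1\ge\dots\ge\rho_n$. Put $\gamma_\rho=\sum_\theta\theta^sb_{\rho/\theta^2}$. Then $\|\gamma\|_{\ell^2}\lesssim E$. Define the unitary operator
$$U=e^{-i\Psi_1}e^{-i\Psi_2}\cdots e^{-i\Psi_n}.$$

**Step 1: The conjugation error.** Differentiating the product gives
$$i\tilde U'\tilde U^*=\sum_j\int_0^1V_{j,\tau}\tilde B_jV_{j,\tau}^*\,d\tau,\qquad V_{j,\tau}=e^{-i\tilde\Psi_1}\cdots e^{-i\tilde\Psi_{j-1}}e^{-i\tau\tilde\Psi_j}.$$
By unitarity, $\|V_{j,\tau}-1\|\le\sum_{l\le j}\|\Psi_l\|$. Hence (9.4) and the ordering yield
$$\|\tilde B-i\tilde U'\tilde U^*\|_{L^1}\le2\sum_{l\le j}\|\Psi_l\|_{L^2}\|B_j\|_{L^2}\lesssim\sum_{\rho'\ge\rho}(\rho/\rho')^{1/2}\gamma_{\rho'}\gamma_\rho\lesssim E^2.$$
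The unitary family $W=\tilde U^*\Sigma$ satisfies $iW'=\tilde U^*(\tilde B-i\tilde U'\tilde U^*)\Sigma$. Thus
$$\Sigma=\tilde UW,\qquad\|W'\|_{L^1}\lesssim E^2.\tag{9.6}$$

**Step 2: Time differences.** For self-adjoint operators, $\|e^{-iC_1}-e^{-iC_2}\|\le\|C_1-C_2\|$. So (9.4) gives
$$\|\tilde U(\cdot+h)-\tilde U\|_{L^2}\lesssim\sum_\rho\gamma_\rho\min(\rho^{-1/2},h\rho^{1/2})\lesssim Eh^{1/2}.$$
Also $\|W(\cdot+h)-W\|_{L^2}^2\le2h\|W'\|_{L^1}$. This proves the second bound in (9.3).

**Step 3: Dispersion.** We verify (9.1) for $\mathcal U(t)=e^{-itH}\tilde U(t)P''$. Let $T=|t-t'|\ge1$. Write $U=U^{hi}U^{lo}$, where $U^{hi}$ contains the factors with $\rho_j\ge T^{-4}$. Then
$$\|\tilde U^{lo}(t)\tilde U^{lo}(t')^*-1\|\le T^{1/2}\sum_{\rho_j<T^{-4}}\|B_j\|_{L^2}\lesssim ET^{-3/2},$$
and consequently
$$\mathcal U(t)\mathcal U(t')^*=U^{hi}(t)\,e^{-i(t-t')H}P''^2\,U^{hi}(t')^*+O(ET^{-3/2}).\tag{9.7}$$

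Let $w$ be the weight of (9.2), centered in $q$, with $L=R+T^{1/36}$. It satisfies $|w(x)/w(y)-1|\lesssim L^{-1}\langle x-y\rangle^d$. By (9.5) and Schur's test,
$$\|w\Psi_jw^{-1}-\Psi_j\|\lesssim EL^{-1}\theta_j^{-4d-4}.$$
Because $\Psi_j$ is self-adjoint, Gronwall's inequality gives $\|we^{i\Psi_j}w^{-1}\|\le\exp\|w\Psi_jw^{-1}-\Psi_j\|$.

The factors of $U^{hi}$ have $\mu_j\ge T^{-4}$ and $\theta_j\ge T^{-4\kappa}$. Therefore
$$\sum_{\rho_j\ge T^{-4}}\theta_j^{-4d-4}\lesssim\log(2T)\,T^{16\kappa(d+1)}\lesssim T^{1/36}\le L.$$
It follows that $\|wU^{hi}(t)^*1_q\|\lesssim e^{CE}$, and likewise for $q'$ and $t'$. Now (9.7) and (9.2) imply (9.1).

By (9.6), for $f\in\mathcal H$,
$$e^{-itH}\Sigma(t)f=\mathcal U(t)\Big(W(0)f+\int_0^tW'(\tau)f\,d\tau\Big).$$
Lemma 9.1 and Minkowski's inequality give the first bound in (9.3). ∎

### 9.3. Proof of Theorem 5.4

We first prove (5.4) for a solution $\psi\in Y^s\cap Y^r(I)$. Let $B^{(\lambda_2)}$ be the operator of Proposition 9.4 rescaled to frequency $\lambda_2$. Then
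$$(i\partial_t-H_m-B^{(\lambda_2)})\psi_{\lambda_2}=F_{\lambda_2}+\mathcal R_{\lambda_2},\qquad\mathcal R_{\lambda_2}=P_{\lambda_2}((\alpha\cdot A)\psi)-B^{(\lambda_2)}\psi_{\lambda_2}.$$
Lemma 9.2 bounds the $S$ norms. The equation and (8.4) then bound the remaining part of $Y^r$. Thus
$$\|\psi\|_{Y^r}\le C_E\big(\|\psi(t_0)\|_{H^r_m}+\|F\|_{\mathcal N^r}+\|\mathcal R\|_r\big),\qquad\|\mathcal R\|_r^2=\sum_{\lambda_2}\lambda_2^{2r}\|\mathcal R_{\lambda_2}\|_N^2,\tag{9.8}$$
with $C_E$ independent of $K$. We split $\mathcal R$ into three parts.

**Step 1: Potentials with $\mu\le\lambda_2/K$.** Scale to $\lambda_2=1$. The contribution of $A_\mu$ is $C_\mu\psi$, where
$$C_\mu=P_1\sum_\sigma\Pi_\sigma(\alpha\cdot A_\mu)\Pi_{-\sigma}P'+\sum_\theta[P_1,B_{\mu,\theta}]+\sum_{\theta<\mu^\kappa}B_{\mu,\theta}P_1.$$
Suppose an operator $\tilde C$ has time spectrum in $|\tau|\ge\rho$. Then $\int\langle CQ_{<\rho/8}u,Q_{<\rho/8}v\rangle\,dt=0$, so (3.1) gives
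$$\|Cu\|_N\lesssim\rho^{-1/2}\|C\|_{L^2}\|u\|_X.$$
We apply this to the three terms of $C_\mu$.

- The first has spectrum in $|\tau|\gtrsim1$. Since $\|A_\mu\|_{L^2L^\infty}\lesssim\mu^{1/2}b_\mu$, it contributes $\mu^{1/2}b_\mu$.
- For the second, use both (9.4) and $\|[P_1,A_\mu]\|\lesssim\mu\|A_\mu\|_{L^\infty}$. It contributes $\sum_\theta\min(\theta^s,\mu/\theta)b_\mu\lesssim\mu^{1/3}b_\mu$.
- By (9.4), the third contributes $\mu^{\kappa/2}b_\mu$.

Only input frequencies $\lambda_1\simeq\lambda_2$ occur. So this part of $\|\mathcal R\|_r$ is $\lesssim EK^{-\kappa/2}\|\psi\|_{Y^r}$.

**Step 2: Terms with $\mu>\lambda_2/K$ and $\nu/\lambda\le K^{-2}$.** For large $K$, the smallest frequency here belongs to a spinor. By (8.5) and $r-s\le\delta/4$, these terms contribute $\lesssim EK^{-\delta}\|\psi\|_{Y^r}$.

**Step 3: Terms with $\mu>\lambda_2/K$ and $\nu/\lambda>K^{-2}$.** For each $\lambda_2$ there are $O_K(1)$ such terms. Test against $v$, which we may take supported in $I$, and expand by (7.2). Since $a$ is free, $\Lambda_{0,\theta}=0$. By Proposition 7.3(1), the terms with $\theta<\theta_0$ total at most
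$$C_KE\theta_0^{1/2}\|\psi_{\lambda_1}\|_{S_{\lambda_1}}\|v\|_X.$$

For $\theta\ge\theta_0$ use the form $\Gamma$, with $a_\mu$ in $L^\infty_x$ and the spinor carrying $\dot Q_\theta$ in $L^2L^2$. Put $h_\mu(t)=\mu\langle\mu t\rangle^{-2}$. The other spinor $f$ is supported in $I$, so
$$\|Q_\theta f(t)\|_{L^2}^2+\|Q_{\theta/2}f(t)\|_{L^2}^2\lesssim_{K,\theta_0}(1_I+h_\mu*1_I)(t)\,\|f\|_X^2.$$
These terms are therefore bounded by $C_{K,\theta_0}(\int_Ig)^{1/2}\|\psi_{\lambda_1}\|_X\|v\|_X$, where
$$g=\sum_\mu\mu^{-1}\big(\|a_\mu\|_{L^\infty_x}^2+h_\mu*\|a_\mu\|^2_{L^\infty_x}\big),\qquad\int_{\mathbb R}g\lesssim E^2.$$

**Step 4: Absorption.** Steps 1–3 give
$$\|\mathcal R\|_r\lesssim\Big(EK^{-\kappa/2}+C_KE\theta_0^{1/2}+C_{K,\theta_0}\Big(\int_Ig\Big)^{1/2}\Big)\|\psi\|_{Y^r(I)}.$$
Choose first $K$ and then $\theta_0$ in terms of $E$. Then divide $I$ into $O_E(1)$ intervals on each of which $\int g$ is small enough to absorb $\mathcal R$ in (9.8). Iterating over these intervals proves (5.4). Uniqueness follows.

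**Step 5: Existence.** Truncate $A$, $\psi_0$ and $F$ to the dyadic frequencies in $[2^{-n},2^n]$. The truncated potential has bounded derivatives of all orders. Picard iteration therefore gives a solution $\psi^n$ that is continuous in every inhomogeneous Sobolev space. By Lemma 5.1 and Bernstein's inequality, $\psi^n\in Y^s\cap Y^{s'}$ on bounded intervals. Hence (5.4) holds for $\psi^n$, uniformly in $n$ and in the interval.

By (8.4) and the equation, each sequence $(P_\lambda\psi^n)_n$ is locally equicontinuous in $L^2$. So a subsequence of $\psi^n(t)$ converges weakly in $H^s_m$ for every $t$. The truncated potentials converge strongly in $L^d$ at each time, so the limit $\psi$ solves the equation.

The $S_\lambda$ norms are lower semicontinuous under this convergence, and (8.4) bounds the rest of the $Y^r$ norm. Each $\psi_\lambda$ is continuous in $L^2$, and $\sum_\lambda\lambda^{2r}\|\psi_\lambda\|^2_{L^\infty L^2}<\infty$. Hence $\psi\in C(I;H^r_m)$. This proves Theorem 5.4 and completes the proof of Theorem 1.1. ∎
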